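\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CS}{\mathcal S}
\newcommand{\be}{\mathbf e}
\newcommand{\sca}[2]{\langle#1,#2\rangle}
\renewcommand{\Re}{{\rm Re\,}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Elliptic operators with incomplete eigenfunctions:\\ the optimality of Agmon's angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The generalized eigenfunctions of a second order elliptic operator on a closed $n$-dimensional manifold are complete if the principal symbol stays in a sector of opening less than $2\pi/n$. We prove that this angle cannot be increased. For every $n\geq2$ and every larger opening, we construct on the torus $\T^n$ a scalar operator with real analytic coefficients and simple positive eigenvalues, whose eigenfunctions span a closed subspace of infinite codimension. In particular, strong ellipticity implies completeness on closed manifolds only in dimensions one and two. We also obtain incomplete Dirichlet problems, and autonomous parabolic equations with solutions that decay faster than any exponential.
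\end{abstract}

\section{Introduction}\label{s1}

Diffusion equations $\partial_tu+Au=0$ with complex coefficients arise in magnetic resonance, superconductivity and hydrodynamic stability. Their solutions are usually studied by expansion in eigenmodes. Since $A$ is not selfadjoint, one must first know whether its generalized eigenfunctions span a dense subspace of $L^2$. This property is called completeness.

Let $A$ be a second order elliptic differential operator with smooth coefficients on a closed manifold of dimension $n$. Assume that its principal symbol takes its values in a closed sector with vertex $0$ and opening $\theta<2\pi$. Then $A$ has compact resolvent, and completeness holds if
\begin{equation}\label{agmon}
\theta<2\pi/n\,.
\end{equation}
This goes back to Keldysh \cite{Ke} and Browder \cite{Br} for real principal symbols, and to Agmon \cite{Ag1,Ag2} in general; see \cite{Agr} for closed manifolds. For operators of order $2k$ the bound is $2k\pi/n$. The proof is by complex analysis. If $f$ is orthogonal to all generalized eigenfunctions, then $\lambda\mapsto\sca{(A-\lambda)^{-1}g}{f}$ is entire of order at most $n/2$ and decays outside the sector. Under \eqref{agmon} it vanishes by the Phragm\'en--Lindel\"of principle.

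In this article we ask whether \eqref{agmon} is really needed. The main case is that of strongly elliptic operators ($\theta<\pi$), all of which satisfy \eqref{agmon} when $n\leq2$, but not when $n\geq3$. To our knowledge the question has remained open since \cite{Ag1}, and no incomplete example was known for any $\theta<2\pi$. Incomplete abstract compact operators have been known since Hamburger \cite{Ha}. In the pathological elliptic examples of Seeley \cite{Se} and of Agranovich and Markus \cite{AM}, however, the values of the principal symbol cover all directions. On the other hand, several one-dimensional operators are complete although they violate the corresponding angle condition \cite{GHH,SS,Tu}.

The last of these phenomena was analyzed by Grebenkov, Helffer and Henry \cite{GHH} for the complex Airy operator with a semi-permeable barrier. Their key idea is to study the resolvent along the positive real axis, in the middle of the numerical range. There the free resolvent is exponentially large, the transmission condition cancels this growth, and completeness follows. Thus, beyond the critical angle, completeness can be decided by the way in which exponentially large one-dimensional resolvents are coupled on the positive axis.

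Our construction shows a similar effect in the opposite direction. On $\T^n$, the operator $-(1-be^{ix_1})^\kappa\Delta$ is a direct sum of one-dimensional operators, which we call channels. At energy $\mu>0$ and for $b$ close to $1$, a channel of frequency $L$ amplifies by a factor $\exp(cL(\mu/L^2)^{1/\kappa})$. We add a first order term that transmits the output of each channel to the input of the next one. The $L^{n-1}$ channels then amplify in series, by
\[
\exp\big(c\,\mu^{1/\kappa}L^{\,n-2/\kappa}\big)\,.
\]
Making a vector orthogonal to the eigenfunctions of energy at most $\mu$ costs a factor $\exp(C\mu^{n/2})$. When $L/\sqrt\mu$ is large, the gain exceeds the cost precisely if $\kappa\pi>2\pi/n$.

Section \ref{s2} treats a single channel. In Section \ref{s3} we define the operator on $\T^n$ and compute its spectrum, using a triangular structure of the kind introduced by Gasymov \cite{Ga} (see also \cite{GU}). Sections \ref{s4} and \ref{s5} give upper and lower bounds for the eigenfunctions. The lower bound holds for random transmission coefficients; random perturbations are a familiar tool for non-selfadjoint operators \cite{Sj}, where they serve to prove Weyl laws. Incompleteness is proved in Section \ref{s6}. Two appendices contain a lattice point estimate and the inequality of Carbery and Wright.

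Our main result is the following.

\begin{theorem}\label{main}
Let $n\geq2$ and $2\pi/n<\theta<2\pi$. There exist $\kappa\in(0,\theta/\pi)$, $b\in(0,1)$ and a first order differential operator $A_1$ with real analytic complex coefficients on $\T^n$ such that
\[
A=-(1-be^{ix_1})^\kappa\Delta+A_1\,,\qquad \mathcal D(A)=H^2(\T^n)\,,
\]
has the following properties. Its principal symbol takes its values in the sector $|\arg z|<\theta/2$. Its eigenvalues are positive and algebraically simple. The closed span of its eigenfunctions has infinite codimension in $L^2(\T^n)$.
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(i)] If $1\leq k<n$ and $2k\pi/n<\theta<2\pi$, there is an incomplete elliptic operator of order $2k$ on $\T^n$ whose principal symbol lies in a sector of opening $\theta$.
\item[(ii)] If $n\geq3$, there are a strongly elliptic second order operator $B$ on $\T^n$ and a solution $u\not\equiv0$ of $\partial_tu+Bu=0$ such that $e^{\omega t}\|u(t)\|_{L^2}\to0$ as $t\to+\infty$, for every $\omega$.
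\item[(iii)] In every dimension at least $4$, there is a strongly elliptic second order operator, on a bounded Euclidean domain with analytic boundary, whose Dirichlet realization is incomplete.
\end{enumerate}
In all three cases the coefficients are real analytic.
\end{corollary}

The equation in (ii) is autonomous, unlike Meshkov's example \cite{Me} of superexponential decay, which uses a time dependent potential. Note that we do not treat the limiting opening $\theta=2\pi/n$, nor the Dirichlet problem in dimension $3$. The operator $A_1$ is not explicit: it is almost any member of an explicit family (Theorem \ref{precise}).

\section{The one-dimensional model}\label{s2}

From now on we fix $n\geq2$ and $\kappa$ such that
\begin{equation}\label{kappa}
\frac2n<\kappa<\frac2{n-1}\,,\qquad\text{that is}\qquad \sigma:=n-\frac2\kappa\in(0,1)\,.
\end{equation}
We also fix $\alpha\in(0,\frac12)^n$ such that, for some $c>0$,
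\begin{equation}\label{dioph}
{\rm dist}(2\alpha\cdot s,\Z)\geq c\,|s|^{-n-1}\qquad\forall s\in\Z^n\setminus\{0\}\,.
\end{equation}
Almost every $\alpha$ has this property. Constants denoted by $C$, $c$, $C_0$, $C_1$, $C_2$, $C_+$, $c_-$ depend only on $n,\kappa,\alpha$. It is essential that they do not depend on the parameter $b\in[0,1)$. We write $C_b$ for constants that may depend on $b$. Set
\[
\varrho(z)=(1-bz)^{-\kappa}=\sum_{j\geq0}\varrho_jz^j\,,\qquad \varrho_0=1\,,\quad 0\leq\varrho_j\leq(j+1)b^j\,.
\]
We also write $\varrho$ for the function $\varrho(e^{ix_1})$. It satisfies $|\arg\varrho|<\kappa\pi/2$ and $|\varrho|\geq1/4$.

The first lemma measures the amplification in a channel.

\begin{lemma}\label{gain}
Let $0<\mu<P$ and $\epsilon=(\mu/P)^{1/\kappa}$. Let $L$ be an integer with $\epsilon L\geq24$. Then the coefficient of $z^L$ in $(P-\mu\varrho(z))^{-1}$ is at least $b^Le^{\epsilon L/4}/(PL)$.
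\end{lemma}

\begin{proof}
All terms of the series $P^{-1}\sum_N(\mu\varrho/P)^N$ have nonnegative coefficients. Since $\kappa<2$, we can choose $N$ with $a:=N\kappa\in[\epsilon L/4,\epsilon L/3]$. The corresponding term contributes
\[
\frac{\epsilon^ab^L}{P}\,\frac{\Gamma(L+a)}{\Gamma(a)\,L!}\geq\frac{b^L}{PL}\Big(\frac{\epsilon L}{a}\Big)^a\geq\frac{b^L}{PL}\,3^{\epsilon L/4}\,.
\]
We used $\Gamma(L+a)\geq L^{a-1}L!$, which follows from logarithmic convexity, and $\Gamma(a)\leq a^a$.
\end{proof}

The second lemma converts an eigenfunction of a channel into a single exponential. Let $D=-i\,d/dx$.

\begin{lemma}\label{wronskian}
Let $b>0$, $m_1\in\Z$, $\xi=m_1+\alpha_1$ and $\mu\geq\max(\xi^2,2)$. The equation
\[
\big((D+\alpha_1)^2-\xi^2-\mu(\varrho-1)\big)\psi=0
\]
has a unique solution of the form $\psi=\sum_{j\geq0}u_je^{i(m_1+j)x}$ with $u_0=1$. There is an operator $Q=\sum_{j\geq0}e^{ijx}(q_{j,0}+q_{j,1}D)$ such that
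\[
Q\psi=e^{im_1x}\,,\qquad |q_{j,0}|+|q_{j,1}|\leq b^{2j/3}\exp(C_b\sqrt\mu\log\mu)\,.
\]
\end{lemma}

\begin{proof}
Define $u_j^\pm$ by $u_0^\pm=1$ and
\[
j(j\pm2\xi)\,u_j^\pm=\mu\sum_{i=1}^j\varrho_i\,u^\pm_{j-i}\,.
\]
This is possible because $|j\pm2\xi|\geq{\rm dist}(2\alpha_1,\Z)>0$. The equation for $\psi$ is equivalent to $u_j=u_j^+$. The numbers $U_j=b^{-3j/4}|u_j^\pm|$ satisfy $U_j\leq\frac{C_b\mu}{j|j\pm2\xi|}\sum_{i<j}U_i$. Treating $j\leq4\sqrt\mu$ and $j>4\sqrt\mu$ separately, we get
\[
\sum_jU_j\leq\prod_{j\geq1}\Big(1+\frac{C_b\,\mu}{j|j\pm2\xi|}\Big)\leq\exp(C_b\sqrt\mu\log\mu)\,.
\]
Let $v_\pm=\sum_ju_j^\pm e^{ijx}$. The functions $e^{\pm i\xi x}v_\pm$ both solve $(D^2-\xi^2-\mu(\varrho-1))y=0$, so their Wronskian is constant. Computing its mean value gives
\[
v_-(D+\xi)v_+-v_+(D-\xi)v_-=2\xi\,.
\]
Since $\psi=e^{im_1x}v_+$ and $|\xi|\geq\alpha_1$, the operator
\[
Q=\frac1{2\xi}\big(v_-\,(D+\alpha_1)+\xi v_-+iv_-'\big)
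\]
has the required properties.
\end{proof}

\section{The operator on the torus: definition and properties}\label{s3}

We equip $\T^n=(\R/2\pi\Z)^n$ with the normalized measure, and set $e_k=e^{ik\cdot x}$ and $\hat u(k)=\sca u{e_k}$. We write $k=(k_1,k')$ for $k\in\Z^n$, and $\be_1,\dots,\be_n$ for the canonical basis. A \emph{channel} is a line $k'={\rm const}$, and a \emph{layer} is a hyperplane $k_n={\rm const}$.

We order $\Z^n$ by declaring $l\prec k$ if the last nonzero coordinate of $k-l$ is positive. Let
\[
\CS=\{s\in\Z^n: s\succ0,\ s'\neq0\}\,,\qquad p(k)=|k+\alpha|^2\,.
\]
By \eqref{dioph}, the positive numbers $p(k)$ are pairwise distinct.

Put $D_\nu=-i\partial_{x_\nu}$ for $1\leq\nu\leq n$. We use the conventions $D_0=1$ and $l_0=1$ for $l\in\Z^n$. A \emph{transmission operator} is an operator
\[
W=\sum_{s\in\CS}\sum_{\nu=0}^nw_{s,\nu}\,e_sD_\nu\qquad\text{with}\qquad\|W\|_*:=\sum_{s,\nu}(1+|s|)\,|w_{s,\nu}|<\infty\,.
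\]
We study
\begin{equation}\label{defA}
A=\varrho^{-1}\big(p(D)-W\big)\,,\qquad\mathcal D(A)=H^2(\T^n)\,.
\end{equation}
Its principal symbol is $(1-be^{ix_1})^\kappa|\xi|^2$. Let $\|u\|_\varrho=\||\varrho|^{1/2}u\|$, which is equivalent to the $L^2$ norm.

\begin{lemma}\label{resolvent}
Given $b$ and $M$, there is $r_0$ such that, if $\|W\|_*\leq M$ and $r\geq r_0$, then $A+r:H^2\to L^2$ is bijective and $\|(A+r)^{-1}v\|_\varrho\leq Cr^{-1}\|v\|_\varrho$.
\end{lemma}

\begin{proof}
As in \cite{AH,GHH}, we restore coercivity by a multiplier. Let $\vartheta=\arg\varrho$, and consider on $H^1$ the form
\[
a(u,w)=\sca{(p(D)-W+r\varrho)u}{e^{i\vartheta/2}w}\,.
\]
An integration by parts gives, with $C'$ depending on $b$ and $M$,
\[
\Re a(u,u)\geq\cos\frac{\kappa\pi}4\,\big(\|(D+\alpha)u\|^2+r\|u\|_\varrho^2\big)-C'\|u\|_{H^1}\|u\|\,.
\]
For large $r$ the last term is absorbed by half of the first. The equation $(A+r)u=v$ reads $a(u,w)=\sca{\varrho v}{e^{i\vartheta/2}w}$ for all $w\in H^1$. The Lax--Milgram theorem and elliptic regularity give the bijectivity, and the choice $w=u$ gives the bound.
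\end{proof}

In particular $A$ has compact resolvent. The $k$-th Fourier coefficient of $\varrho(A-\lambda)u$ is
\begin{equation}\label{fourier}
(p(k)-\lambda)\hat u(k)-\sum_{l\prec k}T_\lambda(k,l)\hat u(l)\,,
\end{equation}
where
\[
T_\lambda(k,l)=\begin{cases}\lambda\varrho_j&\text{if }k-l=j\be_1,\ j\geq1\,,\\ \sum_\nu w_{s,\nu}\,l_\nu&\text{if }k-l=s\in\CS\,.\end{cases}
\]

\begin{lemma}\label{triangular}
Let $\mathcal I\subset\Z^n$ be such that $l\prec k\in\mathcal I$ implies $l\in\mathcal I$, and let $u\in H^2$. Assume that \eqref{fourier} vanishes for all $k\in\mathcal I$, and that $\hat u(k)=0$ whenever $k\in\mathcal I$ and $p(k)=\lambda$. Then $\hat u=0$ on $\mathcal I$.
\end{lemma}

\begin{proof}
We have $\sum_l|T_\lambda(k,l)|\leq|\lambda|\varrho(1)+\|W\|_*(1+|k|)$. Hence
\[
|\hat u(k)|\leq\tfrac12\sup_{l\prec k}|\hat u(l)|
\]
for all $k\in\mathcal I$, except at finitely many points $k^1\prec\dots\prec k^N$ of $\mathcal I$. Suppose that $\hat u(k^j)=0$ for $j<i$. Then the supremum of $|\hat u|$ on $\{k\prec k^i\}$ is at most half of itself, so it is zero. The assumptions now give $\hat u(k^i)=0$. By induction $\hat u$ vanishes at all the $k^i$, and the same argument then applies to the supremum on $\mathcal I$.
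\end{proof}

Let $\Pi_R$ be the orthogonal projector onto the closed span of $\{e_k:k_n\leq R\}$.

\begin{proposition}\label{spectrum}
The spectrum of $A$ consists of the numbers $p(m)$, $m\in\Z^n$, and they are algebraically simple eigenvalues. The eigenfunction $\varphi_m$ can be normalized so that $\hat\varphi_m(m)=1$, and $\hat\varphi_m(k)=0$ for $k\prec m$. For $r\geq r_0$, the resolvent $(A+r)^{-1}$ preserves $\ker\Pi_R$.
\end{proposition}

\begin{proof}
Lemma \ref{triangular} with $\mathcal I=\Z^n$ shows that the spectrum is contained in $p(\Z^n)$. This remains true when $(b,W)$ is replaced by $(tb,tW)$, $0\leq t\leq1$. The Riesz projector at $p(m)$ is therefore continuous in $t$, and it has rank one at $t=0$. This proves the first statement. The others follow from Lemma \ref{triangular} with $\mathcal I=\{k\prec m\}$, $\mathcal I=\Z^n$ and $\mathcal I=\{k_n\leq R\}$.
\end{proof}

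\section{Upper bound for the eigenfunctions}\label{s4}

Fix $m$ and let $\mu=p(m)$. For $m\preceq l\prec k$, set $G(k,l)=T_\mu(k,l)/(p(k)-\mu)$. By \eqref{fourier}, $\hat\varphi_m=\delta_m+G\hat\varphi_m$. Iteration leads to the sum over increasing paths
\begin{equation}\label{paths}
\hat\varphi_m(k)=\sum_{N\geq0}\ \sum_{m=k^0\prec\dots\prec k^N=k}\ \prod_{i=1}^NG(k^i,k^{i-1})\,.
\end{equation}
Let $G^\sharp$ be obtained from $G$ by replacing $p(k)-\mu$ and each term $w_{s,\nu}l_\nu$ by their moduli. Let $\varphi_m^\sharp(k)$ be the right-hand side of \eqref{paths} with $G^\sharp$ in place of $G$.

\begin{proposition}\label{upper}
There is $C_+$ with the following property. Given $b$ and $M$, there is $\mu_0$ such that, if $\|W\|_*\leq M$, $\mu\geq\mu_0$ and $R\geq2\sqrt\mu$, then \eqref{paths} holds and
\begin{align}
\varphi_m^\sharp(k)&\leq\exp(C_+\mu^{1/\kappa}R^\sigma)\qquad\text{for }k_n\leq R\,,\label{up1}\\
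\|\Pi_R\varphi_m\|&\leq\exp(2C_+\mu^{1/\kappa}R^\sigma)\,.\label{up2}
\end{align}
\end{proposition}

\begin{proof}
Let $\tilde p=\max(p,\mu)$. With $C_1$ to be chosen, define for $l\neq m$ and $k\succeq m$
\[
g(l)=C_1\Big(\frac\mu{\tilde p(l)}\Big)^{1/\kappa}+\log_+\frac{\tilde p(l)}{2|p(l)-\mu|}\,,\qquad
\omega(k)=\exp\Big(-\sum_{m\prec l\preceq k}g(l)\Big)\,.
\]

We first bound $\omega$ from below. We have $\tilde p(l)\geq c(\sqrt\mu+|l|)^2$, and $2/\kappa>n-1$ by \eqref{kappa}. Therefore
\[
\sum_{|l_n|\leq R}\tilde p(l)^{-1/\kappa}\leq C\sum_{|j|\leq R}(\sqrt\mu+|j|)^{\sigma-1}\leq CR^\sigma\,.
\]
The logarithmic term in $g$ vanishes when $p(l)\geq2\mu$. By Lemma \ref{counting}, its sum is at most $C\mu^{n/2}\leq C\mu^{1/\kappa}R^\sigma$. Since $|m_n|\leq R$, we obtain
\begin{equation}\label{omega}
\omega(k)^{-1}\leq\exp\big(C(1+C_1)\mu^{1/\kappa}R^\sigma\big)\qquad\text{for }k_n\leq R\,.
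\end{equation}

We next claim that, for suitable $C_1$ and $\mu_0$,
\begin{equation}\label{row}
\sum_{m\preceq l\prec k}G^\sharp(k,l)\,\frac{\omega(k)}{\omega(l)}\leq\frac12\qquad\forall k\succ m\,.
\end{equation}
Write $\tilde p=\tilde p(k)$. The logarithmic term in $g(k)$ allows us to replace the factor $|p(k)-\mu|^{-1}$ by $2/\tilde p$. For $0\leq i\leq\sqrt{\tilde p}$ we have $\tilde p(k-i\be_1)\leq4\tilde p$. So the first term of $g(k-i\be_1)$ is at least $h:=C_1(\mu/4\tilde p)^{1/\kappa}$. The left-hand side of \eqref{row} is thus at most
\[
\frac{2\mu}{\tilde p}\sum_{j\geq1}\varrho_je^{-jh}+2\sum_{j>\sqrt\mu}\varrho_j+\frac{2M(1+|k|)}{\tilde p}\,.
\]
Now $\sum_{j\geq1}\varrho_je^{-jh}\leq(1-e^{-h})^{-\kappa}-1\leq Ch^{-\kappa}$ for all $h>0$. The first term is therefore at most $8CC_1^{-\kappa}$. We fix $C_1$, independently of $b$, so that this is at most $1/4$. The other two terms tend to $0$ as $\mu\to\infty$, uniformly in $k$. This proves \eqref{row}.

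By \eqref{row}, $G$ and $G^\sharp$ have norm at most $1/2$ for the norm $\sup_k\omega(k)|v(k)|$. This justifies \eqref{paths} and gives $\varphi_m^\sharp\leq2/\omega$. Together with \eqref{omega}, it proves \eqref{up1}.

Finally, $u=\Pi_R\varphi_m$ satisfies $p(D)u=\Pi_R(W+\mu\varrho)u$. By interpolation, $\|p(D)u\|\leq C'\mu\|u\|$, with $C'$ depending on $b$ and $M$. The modes with $p(k)>2C'\mu$ thus carry at most a quarter of $\|u\|^2$. Hence $\|u\|\leq C(C'\mu)^{n/4}\sup|\hat u|$, and \eqref{up2} follows for large $\mu$.
\end{proof}

\section{Lower bound for the eigenfunctions}\label{s5}

We now take $b>0$ and restrict ourselves to the transmission operators with coefficients
\begin{equation}\label{family}
w_{s,\nu}=\zeta_{s,\nu}\,\varepsilon_s\,,\qquad\varepsilon_s=b^{|s_1|/2}e^{-|s'|^{3/2}}\,,\qquad|\zeta_{s,\nu}|\leq1\,.
\end{equation}
Then $A$ has real analytic coefficients. Proposition \ref{upper} will always be applied with
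\[
M=M_b:=(n+1)\sum_{s\in\CS}(1+|s|)\,b^{|s_1|/2}e^{-|s'|^{3/2}/2}\,.
\]
The expression ``almost every $\zeta$'' refers to independent $\zeta_{s,\nu}$, uniformly distributed in the unit disc.

Throughout this section we fix $K\geq4$ and assume that
\begin{equation}\label{condb}
-\log b\leq\tfrac1{12}\,(25nK^2)^{-1/\kappa}\,.
\end{equation}
We call a pair $(m,L)\in\Z^n\times\mathbb N$ \emph{admissible} if $4\sqrt\mu\leq L\leq K\sqrt\mu$, where $\mu=p(m)$. For such a pair we set
\[
k^*_L=(L,L-1,\dots,L-1,4L-1)\,,\qquad X=c_-\,\mu^{1/\kappa}L^\sigma\,,\qquad c_-=\tfrac1{20}(25n)^{-1/\kappa}\,.
\]
When $n=2$, this means $k_L^*=(L,4L-1)$.

\begin{proposition}\label{lower}
For almost every $\zeta$, all but finitely many admissible pairs satisfy
\[
|\hat\varphi_m(k_L^*)|\geq\exp(c_-\,\mu^{1/\kappa}L^\sigma)\,.
\]
\end{proposition}

The terms of \eqref{paths} have different signs, so cancellations must be excluded. We first do this for one value of $\zeta$, which depends on $(m,L)$.

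\subsection{A transmission operator without cancellation}

\begin{lemma}\label{test}
For every admissible pair with $L$ large enough, there is $\zeta^0$ such that $\sum|\zeta^0_{s,\nu}|^2\leq1/2$ and the corresponding eigenfunction satisfies $\hat\varphi_m(k^*_L)\geq e^{2X}$.
\end{lemma}

\begin{proof}
For large $L$ we have $|m_n|\leq L/2$. Let $k^0=3L\be_n$, and for $2\leq i\leq n$ let
\[
s^{(i)}=\be_i-L\be_1-(L-1)\sum_{1<j<i}\be_j\ \in\CS\,.
\]
With $Q$ given by Lemma \ref{wronskian}, acting in $x_1$, we take
\begin{equation}\label{Wtest}
W=\eta\,e_{k^0-m}\,Q+\frac1{4nL}\sum_{i=2}^n\varepsilon_{s^{(i)}}\,e_{s^{(i)}}\,(D_n-m_n)\,.
\end{equation}
We call the steps produced by the first term \emph{jumps}, and the others \emph{returns}. The returns contribute at most $1/4$ to $\sum|\zeta^0_{s,\nu}|^2$. The jumps are the steps $s=k^0-m+j\be_1$, $j\geq0$, for which $\varepsilon_s\geq b^{j/2}\exp(-C_bL^{3/2})$. By Lemma \ref{wronskian}, they contribute at most $1/4$ if $\eta=\exp(-C_bL^{3/2})$ with a large enough constant.

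Consider the paths from $m$ to $k_L^*$ with nonzero weight. Returns have weight zero in the layer $k_n=m_n$, because of the factor $D_n-m_n$. So a path first moves in the channel of $m$, and then jumps to the layer $k_n=3L$. A second jump would lead beyond the layer of $k_L^*$.

The series \eqref{paths} converges absolutely, so we may first sum over the part of the path that precedes the jump. This gives the function $e^{im'\cdot x'}\psi(x_1)$, with $\psi$ as in Lemma \ref{wronskian}. The first term of \eqref{Wtest} maps it to $\eta\,e_{k^0}$. Consequently $\hat\varphi_m(k_L^*)$ equals $\eta/(p(k^0)-\mu)$ times the sum of the weights of the paths from $k^0$ to $k^*_L$. These paths stay in the region $k_n\geq3L$, where $p(k)>\mu$ and $k_n-m_n\geq5L/2$. All their weights are therefore nonnegative, and we may keep only some of them.

Consider the box
\[
0\leq k_1\leq L\,,\qquad0\leq k_i\leq L-1\ \ (1<i<n)\,,\qquad3L\leq k_n\leq4L-1\,.
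\]
It meets $L^{n-1}$ channels. We keep the paths that cross each of them in increasing order, from $k_1=0$ to $k_1=L$, and pass from one channel to the next by a return.

In the box we have $p\leq P:=25nL^2$. The crossings of one channel, including the factor $(p-\mu)^{-1}$ at the entry point, have total weight at least the coefficient of $z^L$ in
\[
\sum_{N\geq0}\frac{\mu^N(\varrho(z)-1)^N}{(P-\mu)^{N+1}}=\frac1{P-\mu\varrho(z)}\,.
\]
By Lemma \ref{gain}, this is at least $b^Le^{\epsilon L/4}/(PL)$, where
\[
\epsilon=(\mu/P)^{1/\kappa}\geq(25nK^2)^{-1/\kappa}\,.
\]
A return $s^{(2)}$ contributes a factor at least $c\,b^{L/2}$. There are fewer than $L^{n-2}$ other returns, and each contributes at least $c\,b^{L/2}\exp(-CL^{3/2})$. Altogether, using \eqref{condb},
\[
\log\hat\varphi_m(k_L^*)\geq L^n\Big(\frac\epsilon4+\frac32\log b\Big)-C_bL^{n-1/2}\geq\frac{\epsilon L^n}8-C_bL^{n-1/2}\,.
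\]
For large $L$ this is at least $\epsilon L^n/10$, which equals $2X$.
\end{proof}

\subsection{Proof of Proposition \ref{lower}}

Fix an admissible pair with $L$ large. By \eqref{paths} and \eqref{up1},
\[
\Phi(\zeta):=\hat\varphi_m(k_L^*)=\sum_\gamma a_\gamma\zeta^\gamma
\]
is an absolutely convergent power series, indexed by finitely supported multi-indices $\gamma$. We first show that it is close to a polynomial of degree much smaller than $L^n$.

Let $\delta=3^{1-n}$ and $t=L^\delta$. Define $\tau=(\tau_2,\dots,\tau_n)$ by
\[
\tau_2=t\,,\qquad\tau_i=t+(\tau_2+\dots+\tau_{i-1})^3\,.
\]
Then $|\tau|\leq CL^{1/3}$. Let $s\in\CS$, and let $s_i$ be its last nonzero coordinate, so that $i\geq2$ and $s_i\geq1$. The inequality $xy\leq x^3+\frac12y^{3/2}$ for $x,y\geq0$ gives
\[
\tau\cdot s'\geq\tau_i-(\tau_2+\dots+\tau_{i-1})|s'|\geq t-\tfrac12|s'|^{3/2}\,.
\]
Hence the transmission operator with coefficients $e^{t-\tau\cdot s'}\varepsilon_s$ has norm $\|\cdot\|_*$ at most $M_b$. Along any path from $m$ to $k_L^*$, the vectors $s'$ add up to $(k_L^*-m)'$. Applying \eqref{up1} to this operator with $R=4L$, and using $\mu\leq L^2$, we get
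\[
\sum_\gamma|a_\gamma|\,e^{t|\gamma|}\leq e^{\tau\cdot(k_L^*-m)'}\exp\big(C_+\mu^{1/\kappa}(4L)^\sigma\big)\leq e^{C_2L^n}\,.
\]
Let $d=\lceil C_2L^{n-\delta}\rceil$ and $\Phi_d=\sum_{|\gamma|\leq d}a_\gamma\zeta^\gamma$. It follows that $|\Phi-\Phi_d|\leq1$ whenever all $|\zeta_{s,\nu}|\leq1$.

By Lemma \ref{test} and the Cauchy--Schwarz inequality,
\[
(e^{2X}-1)^2\leq|\Phi_d(\zeta^0)|^2\leq\prod_{s,\nu}\frac1{1-|\zeta^0_{s,\nu}|^2}\sum_{|\gamma|\leq d}|a_\gamma|^2\leq2\sum_{|\gamma|\leq d}|a_\gamma|^2\,.
\]
The monomials are orthogonal, and $\mathbb E|\zeta^\gamma|^2=\prod(1+\gamma_{s,\nu})^{-1}\geq2^{-|\gamma|}$. Therefore $\mathbb E|\Phi_d|^2\geq2^{-d-3}e^{4X}$.

If $|\Phi|<e^X$, then $|\Phi_d|^2<4e^{2X}\leq2^{d+5}e^{-2X}\,\mathbb E|\Phi_d|^2$. We apply Theorem \ref{CW} to $|\Phi_d|^2$, which has degree at most $2d$ in the real and imaginary parts of $\zeta$. This gives
\[
\mathbb P\big(|\Phi|<e^X\big)\leq Cd\,e^{-X/d}\,.
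\]
Since $X\geq c_-K^{-2/\kappa}L^n$, the right-hand side is at most $CL^n\exp(-cK^{-2/\kappa}L^\delta)$. For each $L$ there are at most $CL^n$ admissible pairs. The Borel--Cantelli lemma completes the proof. \qed

\section{Proof of the incompleteness}\label{s6}

\subsection{Interpolation at the eigenvalues}

\begin{lemma}\label{interpolation}
There is $C_0$ with the following property. Let $r$ be large enough, depending on $b$ and $\|W\|_*$. Given complex numbers $y_m$ for $p(m)\leq r$, there is a polynomial $Y$ in $(A+r)^{-1}$ such that
\[
Y\varphi_m=y_m\varphi_m\quad\text{for }p(m)\leq r\,,\qquad\|Y\|\leq\exp(C_0r^{n/2})\max|y_m|\,.
\]
\end{lemma}

\begin{proof}
Take
\[
Y=\sum_{p(m)\leq r}y_m\prod_{\substack{l\neq m\\p(l)\leq r}}\frac{p(m)+r}{p(m)-p(l)}\,(A-p(l))(A+r)^{-1}\,.
\]
By Lemma \ref{resolvent}, each operator $(A-p(l))(A+r)^{-1}$ has norm at most $C$ for $\|\cdot\|_\varrho$. The sum and the products have at most $Cr^{n/2}$ terms. The product of the scalar factors is at most $\exp(Cr^{n/2})$, by Lemma \ref{counting}. Returning to the $L^2$ norm costs a single factor $C_b$, which is absorbed for large $r$.
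\end{proof}

\subsection{Construction of orthogonal vectors}

\begin{theorem}\label{precise}
Assume \eqref{kappa} and \eqref{dioph}. There is $b_0<1$ such that, for every $b\in[b_0,1)$ and almost every $\zeta$, the eigenfunctions of the operator defined by \eqref{defA} and \eqref{family} have an infinite-dimensional orthogonal complement.
\end{theorem}

\begin{proof}
The constants $C_+$, $c_-$ and $C_0$ do not depend on $b$. We can therefore choose, in this order:
\begin{itemize}
\item an integer $\Lambda\geq2$ with $c_-(\Lambda/4)^\sigma\geq2C_++1$;
\item a multiple $N_0$ of $4$ with $N_0\geq8\Lambda$ and $N_0^\sigma\geq C_0\Lambda^n+1$;
\item the number $K=N_0\Lambda/4$, and $b_0$ such that \eqref{condb} holds for $b\geq b_0$.
\end{itemize}
Fix $b\in[b_0,1)$ and a value of $\zeta$ for which Proposition \ref{lower} holds. Set
\[
r_J=\Lambda^{2J}\,,\qquad R_J=N_0\Lambda^J\,,\qquad
\mathcal F_J=\{f\in{\rm Ran}\,\Pi_{R_J}:\ \sca{\varphi_m}f=0\text{ if }p(m)\leq r_J\}\,.
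\]
Each $\mathcal F_J$ has infinite dimension. We claim that, for large $J$, there is a linear map $\mathcal F_J\ni f\mapsto\tilde f\in\mathcal F_{J+1}$ such that
\begin{equation}\label{step}
\|\tilde f-f\|\leq\exp(-r_J^{n/2})\,\|f\|\,.
\end{equation}

Let $L=R_{J+1}/4$. If $r_J<\mu=p(m)\leq r_{J+1}$, then $(m,L)$ is admissible and $R_J\geq2\sqrt\mu$. For such $m$ we put
\[
y_m=\frac{\sca{\varphi_m}f}{\hat\varphi_m(k_L^*)}\,,
\]
and we put $y_m=0$ if $p(m)\leq r_J$. Since $f=\Pi_{R_J}f$, the bound \eqref{up2} and Proposition \ref{lower} give
\[
|y_m|\leq\exp\Big(\big(2C_+-c_-(\Lambda/4)^\sigma\big)\mu^{1/\kappa}R_J^\sigma\Big)\|f\|\leq\exp(-N_0^\sigma r_J^{n/2})\,\|f\|\,.
\]
Let $Y$ be given by Lemma \ref{interpolation} with $r=r_{J+1}$, and define
\[
\tilde f=f-Y^*e_{k_L^*}\,.
\]
This depends linearly on $f$, and \eqref{step} follows from the choice of $N_0$. For $p(m)\leq r_{J+1}$ we have
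\[
\sca{\varphi_m}{\tilde f}=\sca{\varphi_m}f-y_m\hat\varphi_m(k_L^*)=0\,.
\]
By Proposition \ref{spectrum}, $Y^*$ preserves the range of $\Pi_{R_{J+1}}$, and this range contains $e_{k^*_L}$. Thus $\tilde f\in\mathcal F_{J+1}$, which proves the claim.

Choose $J_0$ so large that the claim holds for $J\geq J_0$ and
\[
\prod_{J\geq J_0}\big(1+\exp(-r_J^{n/2})\big)\leq\frac32\,.
\]
Starting from $f\in\mathcal F_{J_0}$ and iterating, we obtain a Cauchy sequence. Its limit $f_\infty$ is orthogonal to every $\varphi_m$, and $\|f_\infty-f\|\leq\|f\|/2$. The linear map $f\mapsto f_\infty$ is therefore injective, and the theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}

Given $\theta>2\pi/n$, choose $\kappa<\theta/\pi$ satisfying \eqref{kappa}. Theorem \ref{main} then follows from Proposition \ref{spectrum} and Theorem \ref{precise}. In the rest of the proof, $\mathcal E$ denotes the closed span of the eigenfunctions of $A$.

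For (i), take $A$ associated with the opening $\theta/k$. The generalized eigenspaces of the compact operator $A^{-k}$ are sums of those of $A^{-1}$. So the generalized eigenfunctions of $A^k$ also span $\mathcal E$.

For (ii), take $\theta\in(2\pi/n,\pi)$ and $B=A^*$. The semigroup $e^{-tB}$ is analytic, compact for $t>0$, and preserves $\mathcal E^\perp$. If $e^{-B}$ had a nonzero eigenvalue on $\mathcal E^\perp$, the corresponding eigenspace would be finite-dimensional and invariant under the semigroup. It would thus contain an eigenvector of $B$. This is impossible, because an eigenvector of $A^*$ for the algebraically simple eigenvalue $p(m)$ is not orthogonal to $\varphi_m$. Hence $e^{-B}$ has spectral radius zero on $\mathcal E^\perp$, and we take $u(t)=e^{-tB}f$ with $0\neq f\in\mathcal E^\perp$.

For (iii), keep the same $A$, with $n\geq3$, and consider $A-\partial_y^2$ on $\T^n\times(0,\pi)$ with Dirichlet conditions. The coefficient of $\sin y$ in a generalized eigenfunction is either zero or a generalized eigenfunction of $A$. So $f(x)\sin y$ is orthogonal to all generalized eigenfunctions when $f\in\mathcal E^\perp$. Finally, $\T^n$ embeds in $\R^{n+1}$ as an analytic hypersurface. A closed tubular neighborhood of it is analytically diffeomorphic to $\T^n\times[0,\pi]$, and we transport the operator to this neighborhood. \qed

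\appendix
\section*{Appendices}

\section{A lattice point estimate}\label{AppA}

\begin{lemma}\label{counting}
For $r\geq1$ and $p(m)\leq r$, we have
\[
\sum_{l\neq m,\ p(l)\leq r}\log\frac{2r}{|p(l)-p(m)|}\leq Cr^{n/2}\,.
\]
\end{lemma}

\begin{proof}
Let $t\geq\sqrt r$, and consider the points $l$ with $p(l)\leq r$ and $|p(l)-p(m)|\leq t$. The unit cubes centered at the points $l+\alpha$ lie in
\[
\big\{\xi\in\R^n:\ |\xi|\leq C\sqrt r,\ \big||\xi|^2-p(m)\big|\leq Ct\big\}\,.
\]
As $n\geq2$, there are at most $Ct\,r^{n/2-1}$ such points.

In particular, at most $Cr^{(n-1)/2}$ terms of the sum have $|p(l)-p(m)|\leq\sqrt r$. Each of them is at most $C\log(2r)$, since $|p(l)-p(m)|\geq c|l-m|^{-n-1}$ by \eqref{dioph}. We group the other terms according to $2^{-j-1}r<|p(l)-p(m)|\leq2^{-j}r$. Their sum is at most $Cr^{n/2}\sum_{j\geq0}(j+2)2^{-j}$.
\end{proof}

\section{The Carbery--Wright inequality}\label{AppB}

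We use the following case of \cite[Theorem 8]{CW}.

\begin{theorem}\label{CW}
There is an absolute constant $C$ such that, for every log-concave probability measure on $\R^N$, every nonzero real polynomial $F$ of degree at most $k$, where $k\geq1$, and every $\eta>0$,
\[
\mathbb P\big(|F|<\eta\,\mathbb E|F|\big)\leq Ck\,\eta^{1/k}\,.
\]
\end{theorem}

The uniform measure on a finite product of discs is log-concave, and $C$ does not depend on $N$. The inequality therefore extends to uniform limits, on a countable product of discs, of polynomials of degree at most $k$ in finitely many variables. The function $|\Phi_d|^2$ of Section \ref{s5} is such a limit, because $\sum|a_\gamma|<\infty$.

\end{document}
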